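# Matrix Clipping Thresholds for Robust Covariance Estimation at the Computational Limit

Claude

*Autonomous unpublished manuscript*

## Abstract

In robust covariance estimation, an adversary replaces a fraction $\eta$ of $n$ samples from a $d$-dimensional Gaussian. Low-degree lower bounds indicate that efficient algorithms need about $d+\eta^2d^2$ samples. The best known algorithm uses $\tilde O(d^{1+\epsilon}+\eta^2d^{2+2\epsilon})$ samples and $n^{O(1/\epsilon)}$ time. We close this gap up to logarithmic factors. We introduce LRS, a robust summation rule in which the adaptive clipping threshold is a matrix. LRS is a single semidefinite program and needs $O(d+\eta^2d^2\log^2 n)$ samples. Its analysis rests on a new certificate for sparse singular values, given by the norm of one explicit matrix. We then reach relative spectral error $\tilde O(\sqrt{d/n}+\eta+(\eta^2d^2/n)^{1/4})$ in polynomial time whenever this quantity is small, together with the corresponding rate for the mean. A hidden-direction attack shows that both rates are optimal, up to logarithms, in the low-degree model.

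## 1 Introduction

Estimating the mean and covariance of a Gaussian from corrupted data is a basic problem of robust statistics. Without computational constraints, the covariance can be estimated in spectral norm with error of order $\sqrt{d/n}+\eta$ (Chen et al., 2018), so $O(d)$ samples suffice. Polynomial-time algorithms with dimension-free error came from Diakonikolas et al. (2016) and Lai et al. (2016), at the price of at least $d^2$ samples. Statistical query lower bounds suggest that this price is unavoidable for constant $\eta$ (Diakonikolas et al., 2017).

The dependence on $\eta$ is less well understood. Sum-of-squares methods based on fourth moments need about $d+\eta d^2$ samples (Barak et al., 2012; Kothari et al., 2018), while low-degree lower bounds stop at $d+\eta^2d^2$ (Mao & Wein, 2021). Closest to our work, Diakonikolas, Hopkins, Pensia & Tiegel (2025a) reduce the problem to certifying sparse singular values of a random matrix. They reach $\tilde O(d^{1+\epsilon}+\eta^2d^{2+2\epsilon})$ samples in time $n^{O(1/\epsilon)}$. At the conjectured threshold itself, their algorithm takes time $n^{O(\log d)}$. This leaves the question that we answer here: *can a polynomial-time algorithm work at the threshold, and with what error?*

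A related construction appears in decentralized learning. Gaucher, Dieuleveut & Hendrikx (2025) build robust gossip from a robust *sum*. It clips its inputs at a threshold computed from the data, and its error is bounded through the second moment of the honest inputs. We prove an analogous bound for sums of positive semidefinite matrices. Our contributions are as follows.

**1 - A convex robust summation rule.** We let the clipping threshold be a matrix. The resulting rule, LRS, is one affine-equivariant semidefinite program. Its error is small relative to the honest sum in every direction.

**2 - Sparse singular value certificates at the threshold.** We certify a nontrivial bound as soon as $n\gg\eta^2d^2\log^2n$, with one eigenvalue computation. This replaces the factor $d^\epsilon$ of earlier work by a logarithmic one, and the time $n^{O(1/\epsilon)}$ by a fixed polynomial.

**3 - Near-optimal rates.** We determine the error achievable in polynomial time for the covariance and for the mean in Mahalanobis norm. The upper bounds are unconditional. The matching lower bounds hold against low-degree polynomials.

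| Method | Samples for relative error $0.1$ | Time |
|---|---|---|
| Kothari et al. (2018) | $\tilde O(d+\eta d^2)$ | polynomial |
| Diakonikolas et al. (2025a) | $\tilde O(d^{1+\epsilon}+\eta^2d^{2+2\epsilon})$ | $n^{O(1/\epsilon)}$ |
| **This paper** | $O(d+\eta^2d^2\log^2n)$ | polynomial |
| Low-degree barrier | $\tilde\Omega(d+\eta^2d^2)$ | |

Section 2 sets up the problem. Section 3 presents LRS and the certificate, and Section 4 derives the estimators. Section 5 gives the attack. All proofs are in the appendices.

## 2 Background

### 2.1 Robust estimation

**Threat model.** Independent samples $x_1,\dots,x_n\in\mathbb R^d$ have unknown mean $\mu$ and covariance $\Sigma\succ0$. An adversary who sees them all replaces at most $b=\eta n$ of them. We observe the result $y_1,\dots,y_n$. The set $S$ of untouched indices is unknown.

**Error criterion.** We use the affine-invariant errors
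$$\mathrm{err}(\hat\Sigma,\Sigma)=\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|\quad\text{and}\quad\|\Sigma^{-1/2}(\hat\mu-\mu)\|.$$

**Conventions.** The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\preceq$ is the Loewner order. The letters $c,C$ and the symbol $\lesssim$ refer to absolute constants. We assume that $b\ge1$ is an integer, $\eta\le1/100$ and $\log n\le d\le n$. If $d<\log n$, one can pad the samples with independent standard Gaussian coordinates, which replaces $d$ by $\lceil\log n\rceil$ in the bounds.

A vector $g$ is *$K$-subgaussian* if $\mathbb Eg=0$, $\mathbb Egg^\top=I$ and $\mathbb Ee^{\langle g,v\rangle}\le e^{K^2\|v\|^2/2}$ for all $v$.

### 2.2 Robust summation by clipping

Suppose that we clip vectors $z_i$ to norm at most $\tau$ and add them. The result differs from $\sum_{i\in S}z_i$ by at most
$$b\tau+\sum_{i\in S}(\|z_i\|-\tau)_+.\tag{1}$$
Gaucher et al. (2025) take $\tau$ to be the $2b$-th largest norm. They deduce from (1) that the squared error is at most $2b\sum_{i\in S}\|z_i\|^2$. The two terms in (1) pay for the outliers and for the honest excess above the threshold. The minimum of (1) over $\tau\geq0$ is the sum of the $b$ largest honest norms.

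**Dimension issue.** For standard Gaussian $x_i$, the matrices $z_i=x_ix_i^\top$ have norm about $d$. After dividing by $n$, (1) is of order $\eta d$. To do better, the threshold has to act on each direction separately.

## 3 The Loewner Robust Summation Framework

The framework has two parts: a matrix version of (1), and a rule that clips its inputs until this bound is small compared with their sum.

### 3.1 Clipping at a matrix threshold

**Definition 3.1 ($b$-cap).** Let $A_1,\dots,A_n\succeq0$ be $d\times d$ matrices. A symmetric matrix $\Gamma$ is a *$b$-cap* of $(A_i)$ if there exist $\Lambda\succeq0$ and a positive semidefinite block matrix $M=(M_{ij})_{0\le i,j\le n}$, with $d\times d$ blocks, such that
$$
\begin{aligned}
&M_{ij}+M_{ji}=0 &&(1\le i<j\le n),\\
&A_i+M_{ii}+M_{0i}+M_{i0}\preceq\Lambda &&(1\le i\le n),\\
&b\Lambda+M_{00}\preceq\Gamma.
\end{aligned}
$$

Here $\Lambda$ is the threshold, $-(M_{ii}+M_{0i}+M_{i0})$ is the excess of $A_i$, and $M_{00}$ pays for the excesses. When $d=1$, the smallest cap is the minimum of (1). When $d>1$, the off-diagonal blocks may be nonzero skew-symmetric matrices, and we will fill them with commutators. The definition can also be read as a matrix sum-of-squares proof of degree two in the indicator of a subset.

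**Lemma 3.2.** *Let $\Gamma$ be a $b$-cap of $(A_i)$. If $s\in[0,1]^n$ and $\sum_is_i\le b$, then $\sum_is_iA_i\preceq\Gamma$.*

### 3.2 The LRS rule

Let $\mathcal W=\{w\in[0,1]^n:\sum_i(1-w_i)\le b\}$ be the set of admissible clipping factors. Given $\beta\in(0,1)$, the *Loewner Robust Sum* solves
$$\text{find }w\in\mathcal W\text{ such that }\beta F\text{ is a }b\text{-cap of }(w_iy_iy_i^\top)_i,\quad\text{where }F=\sum_iw_iy_iy_i^\top,\tag{LRS}$$
and outputs $F$. All constraints are jointly linear or semidefinite in $(w,\Lambda,M)$. So (LRS) is a semidefinite program, and it needs no preliminary estimate of $\Sigma$.

**Theorem 3.3.** *Let $H=\sum_{i\in S}y_iy_i^\top$, and suppose that $\beta H$ is a $b$-cap of $(\mathbf 1_{i\in S}\,y_iy_i^\top)_i$. Then (LRS) is feasible, and every solution satisfies*
$$(1-\beta)H\preceq F\preceq(1-\beta)^{-1}H.$$

The two inequalities follow the resilience argument of Steinhardt et al. (2018). Definition 3.1 makes the search for a resilient reweighting convex.

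### 3.3 Caps for random vectors

For $g_1,\dots,g_n\in\mathbb R^d$, let $\bar A_i=g_ig_i^\top-I$. Let $T$ be the symmetric $nd\times nd$ matrix with blocks
$$T_{ii}=0,\qquad T_{ij}=\bar A_j\bar A_i\quad(i\ne j).$$
Also set
$$\psi=\frac dn+\sqrt\eta+\Big(\frac{\eta^2d^2\log^2n}{n}\Big)^{1/4}.$$

**Theorem 3.4.**

1. *For arbitrary vectors, $\gamma I$ is a $b$-cap of $(g_ig_i^\top)$, where $\gamma=\max_i\|g_i\|^2+2b+2\sqrt{b(1+\|T\|)}$.*
2. *If the $g_i$ are independent standard Gaussians, then $\mathbb E\|T\|\lesssim n+d\sqrt n\log n$. Consequently $\mathbb E\gamma\lesssim\psi n$.*
3. *If the $g_i$ are independent and $K$-subgaussian, then $CK^2\psi n\,I$ is a $b$-cap of $(g_ig_i^\top)$ with probability at least $1-2e^{-d}$.*

**The order of the factors.** The scalars $v^\top\bar A_i\bar A_jv$ and $v^\top\bar A_j\bar A_iv$ are equal, so both orders give a valid certificate. With the natural order $\bar A_i\bar A_j$, the block matrix is close to having rank $d$, and its norm is about $nd$. The reversed order spreads the same Frobenius norm over $nd$ directions. Rearrangements of this kind are known from tensor decomposition (Ge & Ma, 2015). The passage from Gaussian to subgaussian vectors follows Diakonikolas et al. (2025b).

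The square of the *$\eta$-sparse singular value* of the matrix $[g_1\cdots g_n]$ is $\max_{|J|\le b}\|\sum_{i\in J}g_ig_i^\top\|$. Lemma 3.2, Theorem 3.4 and Markov's inequality therefore give the following.

**Corollary 3.5.** *For every matrix, $\sqrt\gamma$ is an upper bound on its $\eta$-sparse singular value. For a standard Gaussian matrix, $\sqrt\gamma\lesssim\sqrt{\psi n}$ with probability at least $0.99$. This bound is $o(\sqrt n)$ whenever $\eta=o(1)$ and $d+\eta^2d^2\log^2n=o(n)$.*

The expression $\sqrt\eta+(\eta^2d^2/n)^{1/4}$ already appears in Diakonikolas et al. (2025a). What is new is that it is attained, up to a logarithm, in fixed polynomial time.

## 4 From robust sums to Gaussian estimators

### 4.1 Subgaussian covariance estimation

**Corollary 4.1.** *Let $x_i=\Sigma^{1/2}g_i$, with $g_i$ independent and $K$-subgaussian. Suppose that $K^2(\psi+\sqrt{d/n})\le c$. Run (LRS) with $\beta=CK^2\psi$, for a suitable absolute constant $C$. With probability at least $1-4e^{-d}$, for every corruption,*
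$$\mathrm{err}(F/n,\Sigma)\lesssim K^2\big(\psi+\sqrt{d/n}\big).$$

For small $\eta$, this gives the sample complexity in the table.

### 4.2 Going below $\sqrt\eta$

The term $\sqrt\eta$ in $\psi$ matters only when $n$ exceeds $d^2$. For Gaussian data, we remove it by repeatedly adding a robust sum of differences to the current estimate, as in robust gossip.

**The Refine procedure.** The input is $z_1,\dots,z_n\in\mathbb R^N$. Start from their coordinate-wise median $m$, and repeat the following step $3\lceil\log_2n\rceil$ times:
$$w\in\arg\min_{w\in\mathcal W}\Big\|\sum_iw_i(z_i-m)(z_i-m)^\top\Big\|,\qquad m\leftarrow m+\frac1n\sum_iw_i(z_i-m).$$

This semidefinite program, and its combination with repeated whitening, follow Cheng et al. (2019a,b). We need an error bound for each direction separately, so that we can apply it to rank-one directions only.

**Lemma 4.2.** *Let $z_1^*,\dots,z_n^*\in\mathbb R^N$, with $N\le n^2$, have empirical mean $\bar m$ and empirical covariance $\bar C$. Put $\sigma^2=\|\bar C\|$. Suppose that $z_i=z_i^*$ for all but at most $b=\eta n$ indices, where $1\le b\le n/25$. Then the output of Refine satisfies, for every unit vector $u$,*
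$$\langle u,m-\bar m\rangle^2\lesssim\eta\big(\sigma^2-u^\top\bar Cu+\Phi(u)+\eta\sigma^2\big),\qquad\Phi(u)=\max_{|J|\le2b}\frac1n\sum_{i\in J}\langle u,z_i^*-\bar m\rangle^2.$$

**Algorithm 1 (robust Gaussian estimation).**

1. Form the $n'=\lfloor n/2\rfloor$ vectors $\tilde y_i=(y_{2i-1}-y_{2i})/\sqrt2$.
2. Run (LRS) on them as in Corollary 4.1, with $K=1$. Set $\hat\Sigma=F/n'$.
3. If $n'\ge d^2\log n'$, repeat the following $\lceil\log_2n\rceil$ times. Run Refine on the symmetric matrices $\hat\Sigma^{-1/2}\tilde y_i\tilde y_i^\top\hat\Sigma^{-1/2}$, with the Frobenius inner product, to get $m$. Replace $\hat\Sigma$ by $\hat\Sigma^{1/2}m\hat\Sigma^{1/2}$.
4. Run Refine on the vectors $\hat\Sigma^{-1/2}y_i$ to get $m$. Output $\hat\Sigma$ and $\hat\mu=\hat\Sigma^{1/2}m$.

**Theorem 4.3.** *Let $x_i\sim\mathcal N(\mu,\Sigma)$, and suppose that*
$$\alpha:=\sqrt{\frac dn}+\eta\log\frac1\eta+\Big(\frac{\eta^2d^2\log^2n}{n}\Big)^{1/4}\le c.$$
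*Algorithm 1 runs in polynomial time. With probability at least $1-C/n$, for every corruption,*
$$\mathrm{err}(\hat\Sigma,\Sigma)\lesssim\alpha,\qquad\|\Sigma^{-1/2}(\hat\mu-\mu)\|\lesssim\sqrt{d/n}+\sqrt{\eta\alpha}.$$

Thus any covariance error $a$ between $C\eta\log(1/\eta)$ and $1$ is reached with $\tilde O(d/a^2+\eta^2d^2/a^4)$ samples. The error for the mean is $\tilde O(\sqrt{d/n}+\eta+\eta^{3/4}(d^2/n)^{1/8})$.

## 5 Attacking efficient estimators

The terms $\sqrt{d/n}+\eta$ are necessary for every estimator of the mean or of the covariance (Chen et al., 2018). We now account for the remaining terms. The method is due to Diakonikolas et al. (2017) and Mao & Wein (2021), and related bounds appear in Diakonikolas et al. (2025a). We give one construction that covers both rates.

**Hidden-direction attack.** Fix $a\in(0,1/2]$. Put $r=\sqrt{a/\eta}$ and $\rho=\sqrt{a\eta}/2$. Draw $u$ uniformly from $\{\pm d^{-1/2}\}^d$, and draw the clean samples from $\mathcal N(\rho u,I-auu^\top)$.

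Independently with probability $\eta$, each sample is replaced by a draw from $\mathcal N(r\xi u,I)$, with a fresh copy of a bounded random variable $\xi$. This variable is chosen so that the mixture has the same first three moments as $\mathcal N(0,I)$. Let $\mathcal P$ be the law of the resulting $n$ points, and let $\mathcal Q=\mathcal N(0,I)^{\otimes n}$.

**Theorem 5.1.** *Suppose that $\eta^2n\ge1$, $D\geq1$ and $a\le c\,(\eta^2d^2/(nD^2))^{1/4}$. Then every polynomial $f$ of degree at most $D$ satisfies*
$$|\mathbb E_{\mathcal P}f-\mathbb E_{\mathcal Q}f|\le\tfrac1{10}\sqrt{\mathrm{Var}_{\mathcal Q}f}.$$
*On the other hand, consider an estimator that, under $2\eta$-corruption, has covariance error at most $a/3$ with probability $p$. It distinguishes $\mathcal P$ from $\mathcal Q$ with probability at least $p-e^{-\eta n/3}$. The same holds for an estimator with mean error at most $\rho/3$.*

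Taking $D$ polylogarithmic matches both rates of Theorem 4.3 up to logarithms. When $\eta^2n<1$, we have $(\eta^2d^2/n)^{1/4}<\sqrt{d/n}$, so the statistical lower bound already suffices.

**Remark 5.2.** Theorem 5.1 is a statement about polynomials. It is the customary evidence for computational hardness, but it does not rule out every efficient algorithm. The low-degree prediction fails for some other problems (Jia & Vijayaraghavan, 2026).

## 6 Conclusion

Letting the clipping threshold be a matrix turns robust covariance estimation into one semidefinite program. Commutators then certify the clean samples down to the conjectured computational threshold. This yields polynomial-time rates for the mean and covariance of a Gaussian that match the low-degree barrier up to logarithms. We have not removed the factor $\log^2n$. We have also not tried to optimize the running time of (LRS), whose matrix variable has side $(n+1)d$.

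## References

- Barak, Brandão, Harrow, Kelner, Steurer, Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. STOC, 2012.
- Chen, Gao, Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. *Annals of Statistics*, 2018.
- Cheng, Diakonikolas, Ge. High-dimensional robust mean estimation in nearly-linear time. SODA, 2019a.
- Cheng, Diakonikolas, Ge, Woodruff. Faster algorithms for high-dimensional robust covariance estimation. COLT, 2019b.
- Diakonikolas, Hopkins, Pensia, Tiegel. SoS certificates for sparse singular values and their applications: robust statistics, subspace distortion, and more. STOC, 2025a. arXiv:2412.21203.
- Diakonikolas, Hopkins, Pensia, Tiegel. SoS certifiability of subgaussian distributions and its algorithmic applications. STOC, 2025b.
- Diakonikolas, Kamath, Kane, Li, Moitra, Stewart. Robust estimators in high dimensions without the computational intractability. FOCS, 2016.
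- Diakonikolas, Kane, Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS, 2017.
- Gaucher, Dieuleveut, Hendrikx. Unified breakdown analysis for Byzantine robust gossip. ICML, 2025. arXiv:2410.10418.
- Ge, Ma. Decomposing overcomplete 3rd order tensors using sum-of-squares algorithms. APPROX/RANDOM, 2015.
- Jia, Vijayaraghavan. Low-degree method fails to predict robust subspace recovery. arXiv:2603.02594, 2026.
- Kothari, Steinhardt, Steurer. Robust moment estimation and improved clustering via sum of squares. STOC, 2018.
- Lai, Rao, Vempala. Agnostic estimation of mean and covariance. FOCS, 2016.
- Mao, Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081, 2021.
- Steinhardt, Charikar, Valiant. Resilience: a criterion for learning in the presence of arbitrary outliers. ITCS, 2018.
- Tropp. An introduction to matrix concentration inequalities. *Foundations and Trends in Machine Learning*, 2015.
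- Tropp. The expected norm of a sum of independent random matrices: an elementary approach. *High Dimensional Probability VII*, 2016.
- Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

## Appendix A: Standard tools

Besides Gaussian concentration, we use four published results.

**Fact 1** (Tropp, 2016). Independent positive semidefinite $N\times N$ matrices $W_i$ satisfy
$$\mathbb E\Big\|\sum_iW_i\Big\|\le2\Big\|\sum_i\mathbb EW_i\Big\|+C\log(2N)\,\mathbb E\max_i\|W_i\|.$$

**Fact 2** (matrix Bernstein; Tropp, 2015). Let $X_i$ be independent centered symmetric $N\times N$ matrices with $\|X_i\|\le L$. Put $v=\|\sum_i\mathbb EX_i^2\|$. Then
$$\mathbb P\Big(\Big\|\sum_iX_i\Big\|\ge s\Big)\le2N\exp\Big(-\frac{s^2/2}{v+Ls/3}\Big).$$

**Fact 3** (Talagrand's comparison inequality; Vershynin, 2018, §8.6). Let $X\in\mathbb R^N$ be $K$-subgaussian, let $Z\in\mathbb R^N$ be standard Gaussian, and let $\nu$ be a seminorm bounded by the Euclidean norm. Then $\nu(X)\le CK(\mathbb E\nu(Z)+s)$ with probability at least $1-2e^{-s^2}$.

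**Fact 4** (Vershynin, 2018, Theorem 4.6.1). If $g_1,\dots,g_n\in\mathbb R^d$ are independent and $K$-subgaussian, and $n\ge d$, then $\|\frac1n\sum_ig_ig_i^\top-I\|\le CK^2\sqrt{d/n}$ with probability at least $1-2e^{-d}$.

For a standard Gaussian $g$ and any square matrix $Y$, we also use
$$\mathbb E\langle gg^\top-I,Y\rangle^2=2\big\|\tfrac12(Y+Y^\top)\big\|_F^2\le2\|Y\|_F^2.\tag{2}$$

## Appendix B: Analysis of LRS

### B.1 Elementary properties of caps

- **Monotonicity.** A cap remains one if the $A_i$ are decreased or $\Gamma$ is increased.
- **Linearity.** Nonnegative combinations of caps are caps of the corresponding combinations of families.
- **Congruence.** If $\Gamma$ caps $(A_i)$, then $P\Gamma P^\top$ caps $(PA_iP^\top)$. To see this, conjugate $\Lambda$ and every block of $M$ by $P$.
- **Trivial cap.** The matrix $\sum_iA_i$ caps $(A_i)$. Take $\Lambda=0$ and $M=\sum_i(e_0-e_i)(e_0-e_i)^\top\otimes A_i$.

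**Proof of Lemma 3.2.** The vertices of the polytope of admissible $s$ are indicators of sets $J$ with $|J|\le b$. It therefore suffices to treat such a set. Since $M\succeq0$ and the off-diagonal blocks cancel in pairs,
$$0\preceq\sum_{i,j\in J\cup\{0\}}M_{ij}=M_{00}+\sum_{i\in J}(M_{ii}+M_{0i}+M_{i0})\preceq M_{00}+b\Lambda-\sum_{i\in J}A_i\preceq\Gamma-\sum_{i\in J}A_i.\qquad\square$$

**Proof of Theorem 3.3.** The indicator of $S$ is feasible. Let $w$ be any solution, and write $A_i=y_iy_i^\top$.

Apply Lemma 3.2 to the cap $\beta F$, with $s$ the indicator of the complement of $S$. This gives $\sum_{i\notin S}w_iA_i\preceq\beta F$, and hence $F\preceq H+\beta F$.

Apply it next to the cap $\beta H$, with $s_i=1-w_i$. This gives $\sum_{i\in S}(1-w_i)A_i\preceq\beta H$, and hence $F\succeq(1-\beta)H$. $\square$

### B.2 Proof of Theorem 3.4, part 1

Write $A_i=g_ig_i^\top$, $t=\|T\|$ and $\theta=\max_i\|g_i\|^2+\sqrt{b(1+t)}$. Let $V=[\theta I,-\bar A_1,\dots,-\bar A_n]$, and set
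$$M=\frac1\theta\left(V^\top V+\begin{pmatrix}0&0\\0&tI-T\end{pmatrix}\right)\succeq0.$$
For distinct $i,j\ge1$, its blocks are
$$M_{00}=\theta I,\qquad M_{0i}=M_{i0}=-\bar A_i,\qquad M_{ii}=\frac{\bar A_i^2+tI}\theta,\qquad M_{ij}=\frac{\bar A_i\bar A_j-\bar A_j\bar A_i}\theta.$$
In particular $M_{ij}+M_{ji}=0$. Moreover,
$$\bar A_i^2=(\|g_i\|^2-2)A_i+I\preceq\|g_i\|^2A_i+I.\tag{3}$$
Since $\|g_i\|^2\le\theta$, it follows that
$$A_i+M_{ii}+M_{0i}+M_{i0}\preceq2A_i+\frac{1+t}\theta I-2(A_i-I)=\Big(2+\frac{1+t}\theta\Big)I=:\Lambda.$$
Finally, $b\Lambda+M_{00}=(2b+b(1+t)/\theta+\theta)I\preceq\gamma I$. $\square$

### B.3 Proof of Theorem 3.4, part 2

**Decoupling.** Let $J$ be a uniformly random subset of $[n]$. Let $T^J$ keep the blocks $(i,j)$ of $T$ with $i\notin J$ and $j\in J$, and set the others to zero. Then $T=4\,\mathbb E_JT^J$.

Take fresh standard Gaussians $h_1,\dots,h_n$ and put $B_j=h_jh_j^\top-I$. Let $T'$ have blocks $T'_{ij}=B_j\bar A_i$ for all $i,j$. For fixed $J$, the retained part of $T^J$ has the law of a submatrix of $T'$. Hence $\mathbb E\|T\|\le4\,\mathbb E\|T'\|$.

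Let $R_i$ be the $i$-th block row of $T'$. Conditionally on $h$, the $R_i$ are independent and identically distributed. Also $\|T'\|^2=\|\sum_iR_i^\top R_i\|$. Fact 1 gives
$$\mathbb E\|T'\|^2\lesssim n\,\mathbb E_h\big\|\mathbb E_gR_1^\top R_1\big\|+\log n\cdot\mathbb E\max_i\|R_i\|^2.\tag{4}$$

**The mean term.** Let $v=(v_1,\dots,v_n)$ with $v_j\in\mathbb R^d$. The $k$-th coordinate of $R_1v=\sum_jB_j\bar A_1v_j$ is $\langle\bar A_1,Y_k\rangle$, where
$$Y_k(l,p)=\sum_jB_j(k,l)\,v_j(p).$$
By (2),
$$\mathbb E_g\|R_1v\|^2\le2\sum_k\|Y_k\|_F^2=2\sum_p\Big\|\sum_jv_j(p)B_j\Big\|_F^2\le2\kappa\|v\|^2,$$
where $\kappa=\|\sum_j\mathrm{vec}(B_j)\mathrm{vec}(B_j)^\top\|$. A second use of Fact 1 and (2), together with $\|B_j\|_F^2\le\|h_j\|^4+d$, gives
$$\mathbb E\kappa\lesssim n+\log n\cdot\mathbb E\max_j\|B_j\|_F^2\lesssim n+d^2\log n.$$

**The maximum term.** Define
$$L=\max_i\max(\|g_i\|^2,\|h_i\|^2),\qquad\omega=\max_{i,j}\frac{\langle h_j,g_i\rangle^2}{\|g_i\|^2},\qquad\zeta=\Big\|\sum_jh_jh_j^\top\Big\|.$$
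The variable $\omega$ is a maximum of $n^2$ squared standard Gaussians. Standard Gaussian tail bounds show that the $L^4$ norms of $L$, $\omega$ and $\zeta$ are $O(d)$, $O(\log n)$ and $O(n)$ respectively.

By (3),
$$R_iR_i^\top=\sum_jB_j\bar A_i^2B_j\preceq L\sum_j(B_jg_i)(B_jg_i)^\top+\sum_jB_j^2.$$
Since $B_jg_i=\langle h_j,g_i\rangle h_j-g_i$, the first sum has norm at most $2L\omega\zeta+2nL$. By (3) applied to $h_j$, the second sum has norm at most $L\zeta+n$. Hölder's inequality gives
$$\mathbb E\max_i\|R_i\|^2\le\mathbb E\big[2L^2\omega\zeta+2nL^2+L\zeta+n\big]\lesssim nd^2\log n.$$

**Conclusion.** Substituting in (4) yields $\mathbb E\|T'\|^2\lesssim n^2+nd^2\log^2n$, which proves the bound on $\mathbb E\|T\|$. By Jensen's inequality,
$$\mathbb E\gamma\lesssim d+\sqrt{bn}+\sqrt{bd\sqrt n\log n}=\psi n.\qquad\square$$

### B.4 Proof of Theorem 3.4, part 3

For $X=(x_1,\dots,x_n)\in\mathbb R^{nd}$, let $\nu(X)$ be the infimum of the $s\geq0$ such that $s^2I$ caps $(x_ix_i^\top)$. The function $\nu$ is absolutely homogeneous.

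The map $x\mapsto xx^\top$ is convex for the Loewner order. By linearity and monotonicity of caps, the set $\{\nu<1\}$ is therefore convex. So $\nu$ is a seminorm. The trivial cap shows that $\nu(X)^2\le\sum_i\|x_i\|^2$.

Parts 1 and 2 give $\mathbb E\nu(Z)\lesssim\sqrt{\psi n}$ for standard Gaussian $Z$. The concatenation of the $g_i$ is $K$-subgaussian. Apply Fact 3 with $s=\sqrt d\le\sqrt{\psi n}$. $\square$

### B.5 Proof of Corollary 4.1

Work on the events of Theorem 3.4(3) and Fact 4. On them, $\gamma_0I$ caps $(g_ig_i^\top)$ and $\|\frac1n\sum_ig_ig_i^\top-I\|\le\varepsilon$, where $\gamma_0=C_0K^2\psi n$ and $\varepsilon=C_0K^2\sqrt{d/n}$. For small $c$, we have $\gamma_0/n+\varepsilon\le1/8$. Take $\beta=4\gamma_0/n\le1/2$.

By Lemma 3.2, the matrix $\tilde H=\sum_{i\in S}g_ig_i^\top$ satisfies
$$(1-\varepsilon-\beta/4)\,nI\preceq\tilde H\preceq(1+\varepsilon)\,nI.$$
In particular $\gamma_0I\preceq\frac\beta2\tilde H$. By monotonicity and congruence, $\frac\beta2H$ caps $(\mathbf 1_{i\in S}\,y_iy_i^\top)$, and so does $\beta H$. Theorem 3.3 now gives $\mathrm{err}(F/n,\Sigma)\le2(\varepsilon+\beta)$. $\square$

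**Numerical precision.** As usual, polynomial time means polynomial in $n$, in the bit length of the data, and in $\log\max(\|\Sigma\|,\|\Sigma^{-1}\|)$.

The feasible set of (LRS) is bounded. Indeed, $\Lambda,M_{00}\preceq\sum_iy_iy_i^\top$. The inequalities $\|M_{0i}\|^2\le\|M_{00}\|\|M_{ii}\|$ and $M_{ii}\preceq\Lambda-M_{0i}-M_{i0}$ then bound the other blocks.

The solution exhibited above has slack $\beta H/2$ in its last constraint. Add small multiples of the identity to $M$ and $\Lambda$, and move $w$ slightly into the interior of $\mathcal W$. This produces a feasible ball, within the subspace defined by the equality constraints, whose radius has polynomial bit length. The ellipsoid method therefore applies. In Refine, it suffices to solve each minimization to within an additive $n\eta\sigma^2$, which only changes constants.

## Appendix C: Proofs for Gaussian estimation

### C.1 Proof of Lemma 4.2

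Let $S$ be the set of indices with $z_i=z_i^*$. Consider one step from $m$ to $m^+$, and put $\delta=\|m-\bar m\|$. Fix a unit vector $u$, and let $p_i=\langle u,z_i^*-m\rangle$.

Set $s_i=1-w_i$ for $i\in S$ and $s_i=1$ otherwise, so that $\sum_is_i\le2b$. Define
$$Q=\frac1n\sum_ip_i^2,\qquad Q_1=\frac1n\sum_{i\notin S}w_i\langle u,z_i-m\rangle^2,\qquad Q_2=\frac1n\sum_is_ip_i^2.$$
Then $u^\top\bar Cu\le Q\le\sigma^2+\delta^2$ and $Q_2\le Q$.

The indicator of $S$ belongs to $\mathcal W$, and its objective value is at most $n(\sigma^2+\delta^2)$. By the optimality of $w$,
$$Q_1+Q-Q_2\le\sigma^2+\delta^2.\tag{5}$$
Since $\bar m=m+\frac1n\sum_i(z_i^*-m)$, the Cauchy–Schwarz inequality gives
$$|\langle u,m^+-\bar m\rangle|=\Big|\frac1n\sum_{i\notin S}w_i\langle u,z_i-m\rangle-\frac1n\sum_is_ip_i\Big|\le\sqrt{\eta Q_1}+\sqrt{2\eta Q_2}.\tag{6}$$

**Contraction.** Both $Q_1$ and $Q_2$ are at most $\sigma^2+\delta^2$. Since $\eta\le1/25$, (6) implies
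$$\|m^+-\bar m\|\le(1+\sqrt2)\sqrt\eta\,(\sigma+\delta)\le\delta/2+2.5\sqrt\eta\,\sigma.$$
By Chebyshev's inequality, in each coordinate more than half of the $z_i$ lie within $2\sigma$ of $\bar m$. So initially $\delta\le2\sigma\sqrt N\le2\sigma n$. As $\eta\ge1/n$, we have $\delta\le6\sqrt\eta\,\sigma$ before the last step.

**Last step.** We have $Q_2\le2\Phi(u)+4\eta\delta^2$. By (5), $Q_1\le\sigma^2-u^\top\bar Cu+\delta^2+Q_2$. Substitute these bounds and $\delta^2\le36\eta\sigma^2$ in (6). $\square$

### C.2 Regularity of Gaussian samples

**Lemma C.1.** *Let $g_1,\dots,g_n$ be independent standard Gaussians with empirical mean $\bar g$. With probability at least $1-C/n$, the following hold.*

1. *$\|\bar g\|+\|\frac1n\sum_ig_ig_i^\top-I\|\lesssim\sqrt{d/n}$.*
2. *For $p\in\{2,4\}$, every unit $v$ and every $|J|\le2b$,*
$$\frac1n\sum_{i\in J}|\langle v,g_i\rangle|^p\lesssim\eta\log^{p/2}\frac1\eta+\frac{d^{p/2}}n.$$
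3. *Suppose that $\lambda:=d\sqrt{(\log n)/n}\le1$. Then the empirical covariance of the $g_ig_i^\top$, as an operator on symmetric matrices, is within $O(\lambda)$ of $2\,\mathrm{Id}$.*

*Proof.* Item 1 follows from Fact 4 and Gaussian concentration.

For item 2, define $f(v)=\max_{|J|\le2b}(\sum_{i\in J}|\langle v,g_i\rangle|^p)^{1/p}$. Fix a unit $v$, let $\tau=(4\log(1/\eta))^{p/2}$, and let $Z$ be a standard Gaussian. Splitting each term at the threshold $\tau$, as in (1), gives
$$\mathbb Ef(v)^p\le2b\tau+n\,\mathbb E(|Z|^p-\tau)_+\lesssim b\log^{p/2}(1/\eta).$$
Moreover, $f(v)$ is a $1$-Lipschitz function of the standard Gaussian vector $(\langle v,g_i\rangle)_i$. So with probability at least $1-e^{-d}$, we have $f(v)\le\mathbb Ef(v)+C\sqrt d$ on a $1/2$-net of the sphere of size at most $5^d$. Since $f$ is a seminorm, its supremum on the sphere is at most twice its maximum on the net.

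For item 3, the vectors $\bar A_i=g_ig_i^\top-I$ have second-moment operator $2\,\mathrm{Id}$ by (2). Replace $\bar A_i$ by zero when $\|g_i\|^2>C_1d$, where $C_1$ is chosen so that this event has probability at most $n^{-8}$. With probability at least $1-1/n$, no vector changes. The second-moment operator changes by $O(d^2/n^4)$.

Fact 2 now applies to the centered outer products, with $L\lesssim d^2$ and $v\lesssim nd^2$. It bounds the deviation of the empirical second moment by $O(\lambda+\lambda^2)$, with probability at least $1-1/n$. Finally, centering subtracts an operator of norm $\|\frac1n\sum_i\bar A_i\|_F^2$, which is $O(d^2/n)$ by item 1. $\square$

### C.3 Proof of Theorem 4.3

**Covariance.** The vectors $\tilde y_i$ form a sample from $\mathcal N(0,\Sigma)$ with at most $b$ replacements. Passing from $(n,\eta)$ to $(n',b/n')$ changes $\alpha$ by a constant factor, and $b/n'\le1/25$. So we drop the primes and write the clean vectors as $\Sigma^{1/2}g_i$.

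Work on the events of Corollary 4.1 and Lemma C.1. These hold uniformly over directions and subsets, so the dependence of $\hat\Sigma$ on the data causes no difficulty.

After step 2, the error is $O(\alpha+\sqrt\eta)$. For small $c$, this is at most $1/2$. If $n<d^2\log n$, then $\sqrt\eta\le\alpha$ and we are done.

Otherwise $\lambda\le1$. Consider a round of step 3 that starts with $a=\mathrm{err}(\hat\Sigma,\Sigma)\le1/2$. Put $P=\hat\Sigma^{-1/2}\Sigma^{1/2}$. Its squared singular values lie in $[1/(1+a),1/(1-a)]$.

The clean inputs of Refine are $z_i^*=Pg_ig_i^\top P^\top$. For symmetric $U$,
$$\langle U,z_i^*\rangle=\langle P^\top UP,g_ig_i^\top\rangle,\qquad\|P^\top UP\|_F=(1+O(a))\|U\|_F.$$
By item 3 of Lemma C.1, all eigenvalues of $\bar C$ are $2+O(a+\lambda)$. For $U=vv^\top$ with $v$ a unit vector, items 1 and 2 give
$$\Phi(U)\lesssim\eta\log^2(1/\eta)+d^2/n\le\eta\log^2(1/\eta)+\lambda.$$
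Apply Lemma 4.2 to all such $U$. In operator norm,
$$\|m-\bar m\|\lesssim\sqrt{\eta a}+\sqrt{\eta\lambda}+\eta\log(1/\eta).$$

The new estimate $\hat\Sigma^+$ satisfies
$$\Sigma^{-1/2}\hat\Sigma^+\Sigma^{-1/2}=P^{-1}(m-\bar m)P^{-\top}+\frac1n\sum_ig_ig_i^\top.$$
Since $\sqrt{\eta\lambda}\le\alpha$, its error is at most $C(\sqrt{\eta a}+\alpha)\le a/2+C'\alpha$. For small $c$, this stays at most $1/2$. After $\lceil\log_2n\rceil$ rounds, the error is at most $1/n+2C'\alpha\lesssim\alpha$.

**Mean.** Now write the original clean samples as $\mu+\Sigma^{1/2}g_i$, and apply Lemma C.1 to these $g_i$. Let $P=\hat\Sigma^{-1/2}\Sigma^{1/2}$ for the final $\hat\Sigma$. The clean inputs of step 4 are $z_i^*=\hat\Sigma^{-1/2}\mu+Pg_i$.

By item 1, all eigenvalues of their empirical covariance are $1+O(\alpha)$. By items 1 and 2, $\Phi(u)\lesssim\eta\log(1/\eta)+d/n\lesssim\alpha$ for every unit $u$. Lemma 4.2 gives $\|m-\bar m\|\lesssim\sqrt{\eta\alpha}$. The claim follows from
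$$\Sigma^{-1/2}(\hat\mu-\mu)=P^{-1}(m-\bar m)+\bar g.$$

Algorithm 1 solves $O(\log^2n)$ semidefinite programs of polynomial size. $\square$

## Appendix D: Proof of Theorem 5.1

**Matching three moments.** Let $\mathrm{He}_k$ be the monic Hermite polynomials. If $X\sim\mathcal N(m,1+v)$, then
$$\sum_k\mathbb E\,\mathrm{He}_k(X)\,\frac{s^k}{k!}=e^{ms+vs^2/2}.$$
For the clean component $\mathcal N(\rho,1-a)$, the expectations for $k=1,2,3$ are $\rho$, $\rho^2-a$ and $\rho^3-3a\rho$. For the outlier component, they are $r^k\mathbb E\xi^k$. The three expectations vanish for the mixture exactly when
$$\mathbb E\xi=-\frac{1-\eta}2,\qquad\mathbb E\xi^2=(1-\eta)\Big(1-\frac\eta4\Big),\qquad\mathbb E\xi^3=(1-\eta)\Big(\frac{3\eta}2-\frac{\eta^2}8\Big).$$

These values prescribe a variance of at least $1/2$ and a bounded skewness $\chi$. The centered law on the two roots of $x^2-\chi x-1$ has variance $1$ and third moment $\chi$. An affine image of it is a suitable $\xi$, with $|\xi|\le C$.

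**Higher moments.** Let $X$ follow the one-dimensional mixture, and put $h_k=\mathbb E\,\mathrm{He}_k(X)/\sqrt{k!}$. Then $h_0=1$ and $h_1=h_2=h_3=0$.

For the clean component and a standard Gaussian $Z$,
$$|\mathbb E\,\mathrm{He}_k|=|\mathbb E(\rho+\mathrm i\sqrt a\,Z)^k|\le(C\sqrt a)^k\sqrt{k!}.$$
For $k\ge2$, we have $a^{k/2}\le\eta r^k$. Adding the outlier component gives $|h_k|\le\eta(Cr)^k$ for all $k\ge4$.

**The low-degree norm.** Let $\mathcal H_\kappa$, for $\kappa\in\mathbb N^d$, be the orthonormal Hermite basis on $\mathbb R^d$. Given $u$, the generating function shows that one sample satisfies
$$\mathbb E\,\mathcal H_\kappa=h_{|\kappa|}\sqrt{|\kappa|!/\kappa!}\;u^\kappa.$$
Let $\Xi$ be the sum of the squared $\mathcal P$-expectations of all product basis polynomials on $(\mathbb R^d)^n$ of degree at most $D$. With $u'$ an independent copy of $u$, the multinomial theorem gives
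$$\Xi=\sum_{k_1+\dots+k_n\le D}\mathbb E\langle u,u'\rangle^{k_1+\dots+k_n}\prod_ih_{k_i}^2.$$
For $l\le D$, we have $0\le\mathbb E\langle u,u'\rangle^l\le(D/d)^{l/2}$. Setting $q=C^2r^2\sqrt{D/d}$, we obtain
$$\Xi\le\Big(1+\eta^2\sum_{k\ge4}q^k\Big)^n.$$

For small $c$, the assumption on $a$ gives
$$n\eta^2q^4=\frac{C^8na^4D^2}{\eta^2d^2}\le\frac1{400}.$$
Since $n\eta^2\ge1$, this also gives $q\le1/2$. Hence $\Xi\le e^{1/200}\le1.01$. Expand $f$ in the Hermite basis and apply Cauchy–Schwarz to its nonconstant part. This yields
$$|\mathbb E_{\mathcal P}f-\mathbb E_{\mathcal Q}f|\le\sqrt{(\Xi-1)\,\mathrm{Var}_{\mathcal Q}f}\le\tfrac1{10}\sqrt{\mathrm{Var}_{\mathcal Q}f}.$$

**Estimators give tests.** Under $\mathcal P$, at most $2\eta n$ samples are replaced, except with probability $e^{-\eta n/3}$.

Suppose that the covariance error is at most $a/3$. Then the smallest eigenvalue of $\hat\Sigma$ is at least $1-a/3$ under $\mathcal Q$. Under $\mathcal P$, it is at most $(1-a)(1+a/3)<1-2a/3$.

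Suppose instead that the mean error is at most $\rho/3$. In both cases $\Sigma\preceq I$, so the Euclidean error is also at most $\rho/3$. Then $\|\hat\mu\|\le\rho/3$ under $\mathcal Q$, and $\|\hat\mu\|\ge2\rho/3$ under $\mathcal P$. $\square$
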